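\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\def\IR{\mathbb R}
\def\g{\gamma}
\def\bdy{\partial}
\def\cS{\mathcal S}

\begin{document}

\title[]{Uniqueness of Lefschetz fibrations on compact Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two positive allowable Lefschetz fibrations over $D^2$ define deformation equivalent Stein surfaces if and only if they have a common positive stabilization. Thus deformation classes of compact Stein surfaces correspond bijectively to stable classes of such fibrations.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Loi and Piergallini \cite{lp} and Akbulut and Ozbagci \cite{ao} showed that the $4$-manifolds underlying compact Stein surfaces are exactly the total spaces of positive allowable Lefschetz fibrations over $D^2$ with bounded fibers (PALF's). By the main theorem of \cite{ao}, each of them carries infinitely many PALF's. Plamenevskaya \cite{pl} made the construction compatible with the contact boundary, and Giroux and Pardon \cite{gp} showed that every deformation class of Stein domains comes from a Lefschetz fibration.

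Here we determine how all the PALF's of one Stein surface are related. We prove that \emph{two PALF's define deformation equivalent Stein surfaces if and only if they become equivalent after positive stabilizations} (Theorem~\ref{main}). There is no hypothesis on the Stein surface or on the fibers. This makes the correspondence of \cite{ao} a bijection, the $4$-dimensional counterpart of Giroux's theorem on open books \cite{g2}.

Giroux and Pardon \cite[\S1.2]{gp} asked whether deformations, cyclic permutations, Hurwitz moves and stabilizations suffice to relate the Lefschetz fibrations of a Weinstein domain; see also \cite[Remark 2.3]{ckl}. Our theorem says that they do in dimension four. (Remark~\ref{marked} describes a finer form of their question which we do not settle.) Lee \cite{le} had checked this for a family of fibrations on cotangent bundles of surfaces. The closest general result is that of Apostolakis, Piergallini and Zuddas \cite{apz}, who found a larger set of moves for achiral fibrations on smooth $2$-handlebodies.

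As in \cite{ao} and \cite{apz}, we build a fibration from a handle decomposition. We then show that its stable class survives every Weinstein handle move. Our diagrams are Rudolph's fences \cite{r}. Their relation to Legendrian graphs is due to Baader and Ishikawa \cite{bi} and Prasolov \cite{pr}; in Section~\ref{fences} we redo the part that we need, because we must keep track of curves on the graph and of the feet of $1$-handles. Giroux's theorem on open books is not used.

\section{Preliminaries}

\subsection{Dehn twists}

Surfaces are oriented, and $\tau_c$ denotes the positive Dehn twist, which makes a path turn right when it meets $c$. Loops are taken up to free homotopy. A loop in a graph \emph{avoids} an edge if it is homotopic in the graph to a loop not using that edge.

\begin{Lem}\label{bigon}
Let $K$ be a graph embedded in a surface, and let $e,f$ be edges joining the same two distinct vertices. Suppose that at both vertices $f$ comes immediately after $e$ in the counterclockwise order, and put $c=e\cup f$. Then $\tau_c^{-1}$ acts on loops in $K-f$ by replacing $e$ with $f$.
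\end{Lem}

\begin{proof}
The other edges lie on one side of $c$ at one vertex, and on the opposite side at the other. So a reduced loop in $K-f$ crosses $c$ once for each passage along $e$, and it turns right to enter $e$. The inverse twist makes it turn left, into $f$.
\end{proof}

\subsection{Positive Lefschetz fibrations}

A \emph{word} $P=(F;\g_1,\dots,\g_m)$ consists of a compact connected surface with nonempty boundary and a sequence of simple closed curves which are nonzero in $H_1(F)$. It describes the PALF with fiber $F$ and these vanishing cycles. Two PALF's are equivalent, preserving the orientations of base and fiber, exactly when their words differ by orientation preserving diffeomorphisms and \emph{Hurwitz moves} (see \cite{gs})
$$(\dots,a,b,\dots)\leftrightarrow(\dots,b,\tau_b(a),\dots),\qquad
(\dots,a,b,\dots)\leftrightarrow(\dots,\tau_a^{-1}(b),a,\dots).$$
In particular we may exchange adjacent disjoint curves, and permute the sequence cyclically.

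\begin{Def}
A \emph{positive stabilization} attaches a $1$-handle to $F$ and inserts in the sequence a curve which crosses its cocore once. The \emph{stable class} $[P]$ is the class of $P$ under the relation generated by equivalence and positive stabilization.
\end{Def}

Thus we may destabilize whenever some proper arc meets one entry once and misses the others.

\begin{Lem}\label{diamond}
If $[P]=[P']$, then $P$ and $P'$ have equivalent iterated positive stabilizations.
\end{Lem}

\begin{proof}
Hurwitz moves bring a stabilizing curve to the end of the word without changing the other entries, and it still crosses the cocore once. Hence equivalent words have the same stabilizations up to equivalence. Given two stabilizations of one word, make the feet of their handles disjoint and perform both. The result is a stabilization of each. By induction, in any chain of moves we can put all stabilizations before all destabilizations.
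\end{proof}

\subsection{The Stein structure of a PALF}\label{stein}

Let $\lambda$ be a Liouville form on a compact connected surface $S$, with completion $\widehat S$ and Liouville field $Z$. Give $\widehat S\times\IR$ the contact form $dz+\lambda$. An embedded graph $g\subset\widehat S$ is \emph{exact} if $\lambda|_g$ is exact. It then has a Legendrian lift $\tilde g$, unique up to vertical translation of its components.

\begin{Lem}\label{exact}
If $H_1(g;\IR)\to H_1(\widehat S;\IR)$ is injective, then $g$ is isotopic to an exact graph, which is unique up to isotopy through exact graphs.
\end{Lem}

\begin{proof}
Represent the classes $b\in H^1(\widehat S;\IR)$, linearly in $b$, by closed forms which on the ends are pulled back from $\bdy S$. The dual vector fields are complete, and their time one maps satisfy $[\phi_b^*\lambda-\lambda]=b$. So $\phi_b(g)$ is exact when $b$ restricts to $-[\lambda|_g]$. A right inverse of the restriction map selects such a $b$ continuously in the embedding, with $b=0$ for exact embeddings.
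\end{proof}

A \emph{realization} of $w=(\g_1,\dots,\g_m)$ is a link $\Lambda_1\cup\dots\cup\Lambda_m$ of lifts of exact representatives of the $\g_i$, such that for $i<j$ the knot $\Lambda_i$ is below $\Lambda_j$ wherever their projections meet. It is unique up to Legendrian isotopy: move the components far apart vertically and use Lemma~\ref{exact}.

We call $S\times[-\delta,\delta]$ a \emph{slab}. The backward flow of the contact field $Z+z\bdy_z$ preserves the slab and carries any compact set into it. So if a slab is embedded in a contact manifold $Y$, we may regard graphs and isotopies in $\widehat S\times\IR$ as lying in $Y$.

The boundary of $S\times D^2$, with corners rounded, contains a slab around a page. For $P=(S;w)$, let $|P|$ be the result of attaching Weinstein handles along a realization of $w$. Two Weinstein (or Stein) domains are \emph{deformation equivalent} if their structures are homotopic after a diffeomorphism. All our domains are connected. We use three known facts.
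\begin{itemize}
\item The deformation class of $|P|$ depends only on $[P]$ \cite[\S1.2]{gp}.
\item Every $4$-dimensional Weinstein domain is deformation equivalent to some $|P|$ \cite[Theorem 1.10]{gp}.
\item Passing from a Stein structure to its Weinstein structure is a bijection on deformation classes (\cite{ce}, see \cite[Theorem 1.1]{ce2}).
\end{itemize}
In this way $|P|$ is the Stein surface of the PALF.

\subsection{Contact structures}\label{contact}

Contact structures are cooriented, and contactomorphisms preserve coorientations. We give $S^3$ its tight structure and identify the complement of a point with $(\IR^3,dz-y\,dx)$. The field $X_0=x\bdy_x+y\bdy_y+2z\bdy_z$ is contact and transverse to the unit sphere.

We use Giroux's convex surfaces \cite{g1,ge}. A generic sphere in a tight manifold has a Morse--Smale characteristic foliation without closed leaves, and is convex with one dividing circle. By the flexibility theorem, any foliation divided by this circle is obtained by moving the sphere in its invariant neighborhood, transversally to the contact vector field.

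By Eliashberg \cite{e}, $S^3$ has only one tight structure, and tight structures on a ball which agree near the boundary are isotopic relative to it. Hence a compact punctured $3$-sphere inside a closed tight manifold has a contact embedding in $S^3$, and two such embeddings differ by a contactomorphism of $S^3$.

A \emph{Legendrian graph} is a finite embedded graph with Legendrian edges, whose tangent rays at each vertex are distinct. We subdivide edges freely. The contact planes order the edges at each vertex cyclically, so the graph thickens to an oriented surface. In $\IR^3$ we use fronts in the $xz$-plane and count cusps as vertices. From left to right, a generic front is a sequence of \emph{events}. Each is a crossing, or a vertex $V^{a,b}$ with $a$ edges on the left and $b$ on the right. The counterclockwise order at a vertex lists the left edges from bottom to top, and then the right edges from bottom to top.

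\begin{Thm}[\cite{bi}, see also {\cite[\S1]{pr}}]\label{reid}
In a generic Legendrian isotopy of a graph, the sequence of events changes by the following moves and their inverses.
\begin{itemize}
\item[(I)] Exchange two consecutive events, one lying above the other, or insert a vertex $V^{1,1}$ on a strand.
\item[(II)] Pass a strand across an event.
\item[(IIIa)] Replace $V^{a,b+1}$ with a left cusp below the $a$ incoming strands, whose upper branch crosses them and becomes the top outgoing strand, followed by a vertex $V^{a+1,b}$ at which the lower branch and the incoming strands end.
\item[(IIIb)] The reflection of \textup{(IIIa)} in a horizontal line.
\item[(IIIc)] The rotations of \textup{(IIIa)} and \textup{(IIIb)} by $180^\circ$.
\end{itemize}
\end{Thm}

The moves (III) occur when an edge at a vertex becomes tangent to $\bdy_y$. Applied to $V^{1,1}$ they give the first Reidemeister move.

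\section{Fences}\label{fences}

\subsection{The fibration of a fence}

Let $D$ be a disk with $\bdy D=\IR\cup\{\infty\}$, increasing counterclockwise. A \emph{letter} is a chord $[ij]=[ji]$ joining distinct points of $\bdy D$, or a single point $[i]$, called a \emph{peg}. A \emph{fence} $u$ is a finite string of letters. Its graph has a vertex for each point that occurs, an edge for each chord, and a free half-edge for each peg. These edges are abstract arcs, disjoint from the interior of $D$.

We allow several fences on disjoint disks, though we display only the one being changed. The pegs are always matched in pairs. Joining matched half-edges gives a graph $\Gamma(u)$. Thicken $D\cup\Gamma(u)$ to a surface $F(u)$, using at each vertex the following counterclockwise order: \emph{the edges in the order of their letters, and then the disk}. We only consider cases where $F(u)$ is connected. Each chord, together with its edge, forms a simple closed curve. Let $t(u)$ be the sequence of these curves, in the order of the letters.

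A \emph{decoration} is a sequence $w$ of homologically nontrivial simple closed curves on the thickening of $\Gamma(u)$. Since $H_1(\Gamma(u))$ injects into $H_1(F(u))$, we obtain a word
$$P(u,w)=(F(u);\,t(u),\,w).$$

A \emph{fan} is a string $[i_1c]\cdots[i_rc]$, with $r\geq0$, where $c,i_1,\dots,i_r$ are distinct and in counterclockwise order.

\begin{Lem}\label{fan}
Let $A,B$ be fans, and let $w=w_1w_2$ decorate $uAB$. Suppose that $w_1$ avoids the edges of $B$ and $w_2$ avoids those of $A$. Then
$$[P(uAB,w)]=[(F(u);t(u),\overline w)],$$
where the bar means that each edge of $A$ and $B$ is replaced by its chord.
\end{Lem}

\begin{proof}
At any vertex the edges of $B$ and the disk come after all edges of $uA$. So the curves $t(B)$ can be pushed off $w_1$, and the word is equivalent to $(t(u),t(A),w_1,t(B),w_2)$.

Let $e_k$ and $f_k$ be the edge and the chord of the letter $[i_kc]$ of $A$. At $c$ the order ends with $e_1,\dots,e_r,f_1,\dots,f_r$, if we ignore $B$. Move $w_1$ to the left past $e_r\cup f_r$, then past $e_{r-1}\cup f_{r-1}$, and so on, applying the inverse twists to it. When we reach $e_k\cup f_k$, the curves lie in the graph where $e_{k+1},\dots,e_r$ have been replaced by their chords. If $f_k$ is added to that graph, it comes immediately after $e_k$ at both ends. By Lemma~\ref{bigon} the move replaces $e_k$ with $f_k$.

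Treating $w_2$ in the same way gives $(t(u),\overline w_1,t(A),\overline w_2,t(B))$. Each edge of $A$ or $B$ is now used only by its own curve in $t(A)$ or $t(B)$, so we can destabilize.
\end{proof}

The first two moves below are, apart from the pegs, the relations among the band generators of the braid group \cite{bkl}.

\begin{Lem}\label{moves}
The following moves preserve $[P(u,w)]$.
\begin{itemize}
\item[(F1)] Exchange adjacent letters which are disjoint in $D$.
\item[(F2)] $[ij][jk]\leftrightarrow[jk][ki]$ if $i,j,k$ are in clockwise order, and $[i][ij]\leftrightarrow[ij][j]$.
\item[(F3)] Delete a chord with an endpoint that occurs in no other letter.
\item[(F4)] Move the last letter to the front.
\end{itemize}
The decoration is carried along by the edge slide in \textup{(F2)} and by the collapse in \textup{(F3)}.
\end{Lem}

\begin{proof}
Move (F1) at most exchanges two disjoint curves, and (F3) is a destabilization.

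In (F2), let $e_1,e_2$ be the two edges and $t_1,t_2$ their curves. The counterclockwise order at $j$ is $e_1$, $e_2$, the chord to $i$, the chord to $k$. So $t_1$ and $t_2$ cross once, and $\tau_{t_2}(t_1)$ runs along $e_1$, $e_2$ and the chord from $k$ to $i$. Slide the end of $e_1$ along $e_2$; it arrives at $k$ immediately after $e_2$. This identifies the two surfaces and takes $(t_2,\tau_{t_2}(t_1))$ to the curves of $[jk][ki]$. The move with a peg is the same slide, and needs no Hurwitz move.

For (F4), Lemma~\ref{fan} reduces $P(u[ij],w)$ to $(t(u),\overline w)$. The word of $[ij]u$ is cyclically $(w,t_1,t(u))$, which is equivalent to $(t_1,\tau_{t_1}(w),t(u))$. Now the edge comes immediately after the chord at both ends, so $\tau_{t_1}(w)=\overline w$ by Lemma~\ref{bigon}. Destabilizing gives the same word as before, up to cyclic order. For a peg, take a new point $j$ and use
$$u[i]\to u[ij][i]\to u[j][ij]\to[ij]u[j]\to[ij][j]u\to[i][ij]u\to[i]u.\qedhere$$
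\end{proof}

\begin{Lem}\label{contract}
Let $v$ be a substring in which $j$ does not occur, and let $v'$ be $v$ with $i$ renamed $j$. Suppose that no point occurring in $v$ lies in the open clockwise arc from $i$ to $j$. Then \textup{(F1)--(F3)} give the following replacements.
\begin{itemize}
\item[(a)] $v[ij]\to v'$, if $i$ occurs nowhere else.
\item[(b)] $[ij]v'\to v$, if $j$ occurs nowhere else.
\item[(c)] $v\to v'$, if $i$ and $j$ occur nowhere else.
\end{itemize}
\end{Lem}

\begin{proof}
We have $v[ij]\leftrightarrow[ij]v'$, using (F2) for the letters containing $i$ and (F1) for the rest. Now apply (F3).
\end{proof}

We refer to (a) and (b) as \emph{contracting} $[ij]$. A special case is
\begin{equation}\label{series}
[ij][jk]\to[ik]\quad\text{if $i,j,k$ are clockwise and $j$ occurs nowhere else.}
\end{equation}

\subsection{The fence of a front}

\begin{Def}
A \emph{decorated graph} $(G,w)$ in a contact manifold is a Legendrian graph $G$, some of whose leaves (univalent vertices) are matched in pairs, with a sequence $w$ of homologically nontrivial simple closed curves on the thickening of $\widehat G$. Here $\widehat G$ is the abstract graph obtained by identifying matched leaves.
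\end{Def}

One should think of two matched leaves as the feet of a $1$-handle.

Let $G\subset\IR^3$ have a generic front. Reading from left to right, we represent each strand by a real number, its \emph{rail}, so that the rails in use at any moment are ordered like the strands. All rails are distinct, and ``just below'' means that no rail in use lies in between.
\begin{itemize}
\item At a crossing, the descending strand trades its rail $p$ for a new rail $p'$ just below that of the other strand. We write $[pp']$.
\item At a vertex with incoming rails $i_1<\dots<i_a$, take a temporary rail $c$ just below them (in the appropriate gap if $a=0$), and then outgoing rails $j_1<\dots<j_b$ just below $c$. We write $I_cJ_c$, where
$$I_c=[i_1c]\cdots[i_ac],\qquad J_c=[cj_1]\cdots[cj_b].$$
At a matched leaf we write $I_c[c]J_c$ instead.
\end{itemize}
Note that $I_cJ_c$ is a fan. For a decorated graph in a disjoint union of copies of $S^3$, we use one disk for each copy. The graph of the resulting fence $u$ is a subdivision of $\widehat G$ with the same cyclic orders, so we may put
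$$\Phi(G,w)=[P(u,w)].$$

\begin{Thm}\label{sphere}
$\Phi(G,w)$ is independent of the choices, and is invariant under Legendrian isotopies and contactomorphisms.
\end{Thm}

\begin{proof}
The admissible choices of rails are defined by inequalities between rails in use at the same time. Along a generic line segment between two choices, the order of the rails changes only by exchanges of two that are never in use together. Such an exchange is Lemma~\ref{contract}(c).

We may also insert a \emph{step}, in which a strand trades its rail $p$ for a rail $p'$ just below it and we write $[pp']$. Indeed this letter can be contracted if $p'$ is chosen very close to $p$.

We now check the moves of Theorem~\ref{reid}, choosing the same incoming and outgoing rails on the two sides of each move. The substrings that we compare have forests as their graphs. A map between forests is determined up to homotopy by its values on the points where the rest of the graph is attached. So the decoration is automatically carried along as it is by the isotopy.

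\smallskip
\emph{Move} (I). Choose all rails of the upper event above those of the lower one, and use (F1). A vertex $V^{1,1}$ consists of two steps.

\smallskip
\emph{Move} (II). Suppose first that the strand descends across the event; this covers the triple point. By \eqref{series} its letters, with a step added if needed, reduce to one chord $[pp']$, where $p$ is above and $p'$ below all rails of the event. This chord commutes with the letters of the event.

If the strand ascends across a vertex, its rail $s$ occurs in none of the letters involved. The two sides are
$$I_cJ_c\,[j_1j_1']\cdots[j_bj_b']\qquad\text{and}\qquad[i_1i_1']\cdots[i_ai_a']\,I'_{c'}J'_{c'},$$
where $I'$ and $J'$ use the primed rails. These lie below $s$ and are ordered like the unprimed ones, which lie above $s$. On the left, contract $[j_1j_1'],\dots,[j_bj_b']$ in turn by Lemma~\ref{contract}(a), to get $I_cJ'_c$. On the right, contract $[i_ai_a'],\dots,[i_1i_1']$ in turn by (b), to get $I_{c'}J'_{c'}$. These agree by (c). A peg at the vertex does not affect the argument.

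\smallskip
\emph{Move} (IIIa). A left cusp with branches $p<q$ gives $[dp][dq]$, which reduces to $[qp]$ by \eqref{series}. After adding a final step, the new side of the move is
$$[qp]\,[i_1i_1']\cdots[i_ai_a']\,[pc]\,I'_cJ_c\,[qq'],$$
where $j_k<q'<c<p<i'_k<q<i_k$ for all indices. Commute $[pc]$ to the left and replace $[qp][pc]$ with $[qc]$. Contract the $[i_ki_k']$ as above, to get $[qc]I_cJ_c[qq']$. Contracting $[qc]$ by (b) leaves $I_qJ_q[qq']$, the string of $V^{a,b+1}$. A peg is again harmless.

\smallskip
\emph{Move} (IIIb). By \eqref{series}, the cusp and the crossings of its lower branch reduce to one chord $[qp]$. We obtain $[qp]I_c[qc]J_c$ with $p<j_k<c<i_k<q$. By (F1) and \eqref{series} this becomes
$$I_c[pq][qc]J_c\to I_c[cp]J_c,$$
as required. At a matched leaf we have $a=b=0$ and must compare $[cp][c]$ with $[c][cp]$. Both reduce to $[p]$ by (F2) and (F3).

\smallskip
\emph{Move} (IIIc). Rotating a front by $180^\circ$ reverses both the string and the order of the rails. This operation preserves the equivalence generated by (F1)--(F3), so the last two cases apply.

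\smallskip
Finally, any graph in $S^3$ lies in a standard ball, and any two contact embeddings of that ball are contact isotopic \cite[\S2.6]{ge}. So the image of $G$ under a contactomorphism of $S^3$ is Legendrian isotopic to $G$.
\end{proof}

\section{Local moves and 1-handles}

\subsection{Local moves}

We need five moves on decorated graphs. The last four are arbitrarily small modifications near a point which is not a matched leaf, and are described by fronts in a Darboux chart at that point.
\begin{itemize}
\item[(M1)] \emph{Deleting.} Remove an isolated vertex, or an edge which $w$ avoids and which has no matched end.
\item[(M2)] \emph{Splitting.} Gather some consecutive left edges of a vertex at a new vertex $V^{a,1}$, whose right edge runs to the old vertex. Or do the same on the right.
\item[(M3)] \emph{Doubling.} Let $w=w_1w_2$. Replace a piece of a strand by the bigon $V^{1,2}V^{2,1}$. Send $w_1$ along its lower edge and $w_2$ along its upper edge.
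\item[(M4)] \emph{Lifting.} Let $w=w_1w_2$. Suppose that at a vertex $V^{a+1,b+1}$ the curves $w_1$ avoid the two top edges and the curves $w_2$ avoid the others. Replace the vertex by $V^{a,b}$ and a strand passing above it.
\item[(M5)] \emph{Detour.} Replace a piece of a strand by a bigon, cut a gap in its lower edge, and match the two new leaves. Send all of $w$ along the lower edge, and put the bigon itself, as a curve in $\widehat G$, at the front of the sequence.
\end{itemize}

\begin{Prop}\label{local}
In a union of copies of $S^3$, the class $\Phi(G,w)$ is invariant under \textup{(M1)--(M5)} and under Hurwitz moves in $w$.
\end{Prop}

\begin{proof}
The statement on Hurwitz moves is clear. For (M1), erasing each letter of the edge is a destabilization. What remains is a fence of the smaller graph with some extra steps.

For the other moves, Theorem~\ref{sphere} lets us assume that the chart is the standard one near the point, and that no other part of the front comes near its image.

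For (M2) on the left, the new string is $I_c[ce]\,K_{c'}[ec']L_{c'}J_{c'}$. Here $K$ and $L$ come from the left edges below and above the gathered ones. Commute $K_{c'}$ to the front, replace $[ce][ec']$ with $[cc']$, and contract $[cc']$. This gives the old string $K_{c'}I_{c'}L_{c'}J_{c'}$. The other case follows by rotation.

For (M3), the bigon gives $[ic][cp][cq][pc'][qc'][c'j]$ with $c'<p<q<c$. Exchange the two middle letters and use \eqref{series} twice, to get $[ic][cc'][cc'][c'j]$. The first $[cc']$ is the lower edge. The original strand, with three steps, gives $[ic][cc'][c'j]$. By (F4) the two fences become $u[cc'][cc']$ and $u[cc']$, and Lemma~\ref{fan} reduces both to the same word.

For (M4), let $p$ and $p'$ be the rails of the top left and top right edges. The vertex gives the fan $I_c[pc]J_c[cp']$. After the move we have the fan $A=I_cJ_c$, and we follow it by the step $B=[pp']$. By (F4) we may put these strings at the ends of their fences. Lemma~\ref{fan} replaces all their edges by chords, and the results agree because $D$ is simply connected.

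For (M5), let $c$ be the new curve and $w'$ the rerouted sequence. The upper edge comes immediately after the lower one at both vertices, so $\tau_c^{-1}(w')=w$ by Lemma~\ref{bigon}. Thus Hurwitz moves change $(c,w')$ into $(w,c)$. Now only $c$ uses the band joining the two new pegs. Destabilize, and remove the two remaining stubs by (M1).
\end{proof}

\subsection{Cutting along spheres}

Spheres are assumed to be transverse to the graph and to miss its vertices.

\begin{Lem}\label{neck}
Let $G$ be a Legendrian graph and $\sigma$ a sphere in a tight manifold, and let $U$ be a neighborhood of $\sigma$. After a small isotopy of $\sigma$, it has a neighborhood $\sigma\times\IR\subset U$ in which the contact structure is $\IR$-invariant and $G$ equals $(G\cap\sigma)\times\IR$. These lines are horizontal strands in a chart $\{x\in\IR,\ |y|<\eta,\ 0<z<1\}$ with contact form $dz-y\,dx$, which $\sigma$ meets in $\{x=0\}$.
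\end{Lem}

\begin{proof}
Generically $\sigma$ is convex, and the points of $G\cap\sigma$ lie on distinct leaves running from a source to a sink. Each of these leaves crosses the dividing circle once. Slide the circle along the leaves until it contains all the points, and take a transverse contact vector field with this dividing set.

A contact Hamiltonian vanishing on $\sigma$ generates a field tangent to $\sigma$. So we may change the Hamiltonian of our field off $\sigma$ without losing transversality. Since it vanishes on $G\cap\sigma$, we can make it vanish on $G$ and have support in a thin collar inside $U$. The field is then tangent to $G$, and its flow gives $\sigma\times\IR$.

Near an arc of the dividing circle containing $G\cap\sigma$, the foliation is given by $dz=0$ for some function $z$. There a multiple of the invariant contact form is $dz-y\,dx$, where $x$ is the $\IR$-coordinate and $y$ is a function on $\sigma$ vanishing on the arc. The contact condition says that $y,z$ are coordinates.
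\end{proof}

\begin{Lem}\label{sum}
Let $G$ lie in a union of copies of $S^3$, and let a sphere $\sigma$ meet it in exactly one point. Cut $G$ there, match the two new leaves, and put the parts $G_1,G_2$ on the two sides of $\sigma$ in separate copies of $S^3$. Then $\Phi$ does not change.
\end{Lem}

\begin{proof}
By Lemma~\ref{neck} and flexibility, we can move $\sigma$ in $\sigma\times\IR$, transversally to the lines, until its foliation and dividing set are those of the unit sphere with the field $X_0$. It still meets $G$ once, at a point of the dividing set. By Eliashberg's theorem we may then take the ball containing $G_1$ to be the unit ball.

The orbit of $X_0$ through a point of the dividing set is Legendrian and extends smoothly to the origin. After a small isotopy $G$ follows this orbit across $\sigma$. Shrink $G_1$ by the flow, prolonging the edge along the orbit. Thus $G$ is isotopic to $G_2$ with an arbitrarily small copy of $G_1$ at the tip of its leaf. Pull this tip horizontally to the left of the rest of the front by a contact isotopy. A vertical line now separates $G_1$ from $G_2$ and meets the front once.

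The fence has the form $u_1u_2$, where $u_1$ and $u_2$ share only one point $s$. By Lemma~\ref{contract}(c) the other points of $u_1$ can be moved past those of $u_2$. So assume that, going counterclockwise from $s$, we meet all other points of $u_2$ before those of $u_1$. Take the proper arc in $F(u_1u_2)$ which starts at $s$ between the edges of $u_1$ and those of $u_2$, and crosses $D$ between the two groups of points. It misses $t(u_1u_2)$. Regarding its neighborhood as a band between two pegs identifies our word with that of the fences $u_1[s]$ and $[s]u_2$ on separate disks. Up to (F2) and (F3), these are the fences of $G_1$ and $G_2$.
\end{proof}

From now on $Y$ is a tight contact manifold diffeomorphic to $\#_k\,S^1\times S^2$, with $k\geq0$. A finite set $\cS$ of disjoint spheres in $Y$ is \emph{complete} if it cuts $Y$ into punctured $3$-spheres. Trivial and parallel spheres are allowed.

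Suppose that $\cS$ is complete and that each of its spheres meets a decorated graph $G$ exactly once. Remove thin collars of the spheres, embed each remaining piece in its own $S^3$, and match the two ends of each cut edge. We get a graph $G|\cS$ with the same $\widehat G$ and $w$. By Section~\ref{contact} and Theorem~\ref{sphere}, the class $\Phi(G|\cS,w)$ does not depend on the embeddings.

\begin{Thm}\label{general}
One can assign a stable class $\Phi(Y,G,w)$ to every decorated graph in $Y$, invariant under contactomorphisms, Legendrian isotopies, \textup{(M1)--(M5)} and Hurwitz moves in $w$, and equal to $\Phi(G|\cS,w)$ whenever the latter is defined.
\end{Thm}

\begin{proof}
Let $\cS$ be complete, with a compact product neighborhood $U$. We first modify $G$ inside $U$ so that it meets each sphere once. Apply Lemma~\ref{neck} to a sphere $\sigma$. If no strand crosses it, add a short unused one by (M1). If at least two do, treat the lowest two as follows.
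\begin{enumerate}
\item Apply (M5) to the lower strand, and stretch the upper edge of the bigon across $\sigma$, keeping the two stubs short and away from $\sigma$. This edge carries only the new curve $c$, which comes first in the sequence.
\item Raise this edge until its front touches the next strand at $x=0$, forming a vertex $V^{2,2}$. This is the inverse of (M4), with $w_1=(c)$.
\item By (M2), replace $V^{2,2}$ with $V^{2,1}V^{1,2}$, so that only the middle edge crosses $\sigma$.
\end{enumerate}
The chart is infinitely long, so this can be done with slopes less than $\eta$, and the middle edge can be made as long as we like. Repeat until one strand is left. Doing this at every sphere gives a \emph{reduction} $(G_1,\cS_1)$ of $G$ in $U$. We define $\Phi(Y,G)=\Phi(G_1|\cS_1)$, omitting the decorations from the notation, and show that the choices do not matter.

Let $(G_1,\cS_1)$ and $(G_2,\cS_2)$ be reductions in disjoint sets $U_1$ and $U_2$. Let $G_{12}$ be the result of making both modifications. The order in which they are made affects only the order of two groups of new curves, which are disjoint from each other. By Theorem~\ref{sphere}, Proposition~\ref{local} and Lemma~\ref{sum},
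$$\Phi(G_1|\cS_1)=\Phi(G_{12}|\cS_1)=\Phi(G_{12}|\cS_1\cup\cS_2)=\Phi(G_{12}|\cS_2)=\Phi(G_2|\cS_2).$$
Comparing with a parallel copy of $U$, we see that all reductions in $U$ give the same class. As $U$ may be shrunk, this class depends only on $\cS$. It is unchanged by small perturbations of $\cS$, and it is the same for disjoint complete systems.

For two arbitrary complete systems $\cS,\cS'$ we use the usual surgery argument (cf. \cite{h2}). Make them transverse, and surger a sphere $\sigma\in\cS$ along an innermost disk of $\cS'$, obtaining $\sigma'$ and $\sigma''$. These three spheres bound a piece of the complete system $\cS\cup\{\sigma',\sigma''\}$. Discarding $\sigma$ glues this piece to a different one along a single sphere, so the system remains complete. A parallel copy of it is disjoint from $\cS$ and meets $\cS'$ in fewer circles. By induction $\cS$ and $\cS'$ give the same class.

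So $\Phi(Y,G,w)$ is well defined, and hence invariant under contactomorphisms. A reduction embeds the thickening of $\widehat G$ in that of $\widehat G_1$, preserving $w$, so it commutes with Hurwitz moves. For a move near a point, choose $U$ away from the point and apply Proposition~\ref{local}; in (M3) and (M4) the curves added by the reduction are counted in $w_1$. A Legendrian isotopy can be made stationary in a suitable $U$ for a short time, by composing it with an ambient contact isotopy, and then Theorem~\ref{sphere} applies. Finally, to delete a long edge, delete a short piece of it, shrink the two stubs, and delete them.
\end{proof}

\section{Main theorems}

A Legendrian link $\Lambda\subset Y$ is decorated by its own components. Their order is immaterial, since they are disjoint, and we write $\Phi(Y,\Lambda)$. We will see that this is the stable class of the Stein surface with attaching link $\Lambda$. By a \emph{spine} of a surface we mean an embedded graph of which it is a thickening.

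\begin{Prop}\label{peel}
Let $S\times[-\delta,\delta]\subset Y$ be a slab and $H$ a Legendrian link outside it. Let $(S;w)$ be a word, $\Lambda$ a realization of $w$, and $g$ an exact spine. Decorate $H\cup\tilde g$ by the components of $H$ followed by $w$. Then
$$\Phi(Y,H\cup\tilde g)=\Phi(Y,H\cup\Lambda).$$
\end{Prop}

\begin{proof}
\emph{Step 1: the left side does not depend on $g$.} Any two spines are related by isotopies, expansions of a vertex into an edge, and the inverse collapses (cf. \cite{h1}). Isotopic exact spines have Legendrian isotopic lifts by Lemma~\ref{exact}.

An expansion divides the edges at a vertex into two cyclic intervals. Choose the exact spine and local coordinates so that one interval points to the left and the other to the right. Pull the vertex apart into a short segment of the $x$-axis, and restore the integrals of $\lambda$ along the edges by small perturbations nearby. The result is an exact representative of the expanded spine, and its lift differs from the old one by (M2).

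\smallskip
\emph{Step 2: removing the last curve.} Let $\g$ be the last entry of $w$. It is nonzero in homology, so every component of $S-\g$ meets $\bdy S$. Therefore some spine $g$ contains $\g$ as a smooth cycle, and after collapses $\g$ carries a single vertex.

Make $g$ exact. Near $\tilde\g$ use coordinates $(x,y,z)\in S^1\times\IR^2$ with contact form $dz-y\,dx$, where $(x,y)$ are coordinates on $\widehat S$, the knot $\tilde\g$ is $\{y=z=0\}$, and the vertex is at $x=0$. We can arrange that the other edges at the vertex point left on the side $y>0$ and right on the side $y<0$. Then their fronts lie below $\tilde\g$.

Apply (M3) on $\tilde\g$ with $w_2=(\g)$. The front of the upper edge is the graph of a small function $h$, positive on an open interval. Enlarge this interval by a Legendrian isotopy until it misses only a short arc around $x=0$. By the inverse of (M2), merge both ends of the bigon with the vertex. The two top edges there are now used only by the last curve, which uses no others. So (M4) applies, and leaves $\tilde g$ together with a knot whose front is the graph of a positive function.

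This knot is isotopic to a vertical translate of $\tilde\g$. Since $g$ is embedded, we can raise it as far as we like. So we may assume that it lies above a thinner slab containing $\tilde g$, and add it to $H$. By induction we obtain a realization of $w$, together with a spine carrying no curves. Delete the spine by (M1).
\end{proof}

\begin{Prop}\label{inverse}
If $P=(S;w)$ and $\Lambda\subset Y=\bdy(S\times D^2)$ is a realization of $w$, then $\Phi(Y,\Lambda)=[P]$.
\end{Prop}

\begin{proof}
By Proposition~\ref{peel} we may replace $\Lambda$ with $(\tilde g,w)$, where $g$ is a spine with one vertex. Let $b_1,\dots,b_k$ be the arcs dual to its edges. The spheres $\bdy(b_i\times D^2)$ form a complete system $\cS$, and each meets $\tilde g$ once.

The graph $\tilde g|\cS$ is a star in $S^3$ with $2k$ matched leaves. Shrink and turn its edges until its front is $V^{0,2k}$ followed by the leaves. By (F1)--(F3) its fence reduces to $2k$ pegs at one point. Then $t(u)$ is empty and $F(u)$ is the thickening $S$ of $g$, so the word is $(S;w)$.
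\end{proof}

Next consider a Weinstein cobordism from $Y$ to $Y_+$ with one critical point, of index $2$. Let $K\subset Y$ be its attaching circle and $B\subset Y_+$ its belt circle. The Liouville flow gives a contactomorphism $Y_+-B\to Y-K$, which we write as $L\mapsto L^\downarrow$. The next lemma identifies the Legendrian handle slide (cf. \cite{dg}) with a Hurwitz move.

\begin{Lem}\label{slide}
For a Legendrian link $L\subset Y_+-B$, the class $\Phi(Y,K\cup L^\downarrow)$ depends only on the Legendrian isotopy class of $L$ in $Y_+$.
\end{Lem}

\begin{proof}
By \cite[Proposition 12.12]{ce} we can deform the cobordism, keeping a single nondegenerate critical point, until the Liouville form near that point is $2p\cdot dq+q\cdot dp$ with $p,q\in\IR^2$. By Gray stability and isotopy extension, this does not affect the assertion. The flow is $(e^{-t}q,e^{2t}p)$. After rescaling, it identifies $Y$ near $K$ with $\{|q|=1\}$ and $Y_+$ near $B$ with $\{|p|=1\}$. On $\{|q|=1\}$ write
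$$q=(\cos x,\sin x),\qquad z=p\cdot q,\qquad y=p\cdot(\sin x,-\cos x).$$
The contact form is then $dz-y\,dx$, and $K=\{y=z=0\}$.

A generic isotopy of $L$ crosses $B$ finitely often, each time at one point with distinct tangent lines. It suffices to treat one crossing. Straightening the strand at the double point does not change the isotopy classes of the two resolutions in $Y_+-B$. So we may assume that the moving strand is $p=(1,0)$, $q=(\epsilon,s)$, where $s$ is its parameter and $\epsilon$ passes through $0$, and that the other components are fixed. With $r=\sqrt{\epsilon^2+s^2}$, the image $\Lambda_\epsilon\subset Y$ of the moving component is given near $K$ by
\begin{equation}\label{model}
(\cos x,\sin x)=(\epsilon,s)/r,\qquad y=sr,\qquad z=\epsilon r.
\end{equation}
For $\epsilon=0$ it is an arc ending on the two sides of $K$ at $x=\pm\pi/2$. Let $\Theta$ be the union of this arc and $K$.

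We put $\Theta$ in a slab. Extend $dz-y\,dx$ to a contact form on $Y$, and extend $\{z=0\}$ to a surface containing $\Theta$ and transverse to the Reeb field. The Reeb flow gives a neighborhood $\{|z|<2\delta\}$ of this surface with form $dz+\lambda$, disjoint from the other components. Let $S$ be a thin regular neighborhood of $\Theta$ in the surface. By Stokes' theorem, $\lambda$ has positive integral over each component of $\bdy S$ and small integral over each subarc. So $\lambda+df$ is a Liouville form on $S$ for some $f$ with $|f|<\delta/2$. Replacing $z$ by $z-f$ gives a slab around $\Theta$, with the same projection to $S$.

For small $\epsilon\neq0$, the knot $\Lambda_\epsilon$ lies in this slab. By \eqref{model} its projection is embedded and crosses that of $K$ once. For $\epsilon>0$ the projection is a curve $\g_+$ which turns right along half of $K$, and the knot passes above $K$. For $\epsilon<0$ it is a curve $\g_-$ which turns left along the other half, and the knot passes below $K$. Thus $\g_+=\tau_K(\g_-)$, and the two links realize $(K,\tau_K(\g_-))$ and $(\g_-,K)$. These sequences differ by a Hurwitz move, so the lemma follows from Proposition~\ref{peel} and Theorem~\ref{general}.
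\end{proof}

\begin{Lem}\label{cancel}
Suppose that $K$ meets a sphere $\sigma\subset Y$ transversally in one point, and that $Y_+$ is also a tight connected sum of copies of $S^1\times S^2$ (possibly $S^3$). Then $\Phi(Y,K\cup L^\downarrow)=\Phi(Y_+,L)$.
\end{Lem}

\begin{proof}
A regular neighborhood of $K\cup\sigma$ is a punctured $S^1\times S^2$, and the surgery turns it into a ball $Q\subset Y_+$ containing $B$. Since $Y_+$ is tight, $Q$ lies in a standard ball, which a contact isotopy shrinks away from $L$. By Lemma~\ref{slide} we may therefore assume that $L\cap Q=\emptyset$.

Take a reduction of $L$ along a complete system $\cS$ in $Y_+$, away from $Q$. Then $\cS\cup\{\sigma\}$ is complete in $Y$, and the same modification reduces $K\cup L^\downarrow$. The embeddings in $S^3$ used on the two sides can be chosen to agree outside $Q$. So the two cut graphs differ only by one arc with matched ends, namely $K$ cut open. Shrink this arc and move it away from the rest of the front. Its string reduces to $[j][j]$ for a new point $j$. It contributes one band, used only by $K$ and only once, which is a positive stabilization.
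\end{proof}

\begin{Thm}\label{main}
For two PALF's $P$ and $P'$ the following are equivalent.
\begin{enumerate}
\item The Stein surfaces $|P|$ and $|P'|$ are deformation equivalent.
\item $[P]=[P']$.
\item $P$ and $P'$ become equivalent after finitely many positive stabilizations of each.
\end{enumerate}
Consequently $P\mapsto|P|$ induces a bijection from stable classes of PALF's to deformation classes of compact Stein surfaces.
\end{Thm}

\begin{proof}
By Lemma~\ref{diamond} and Section~\ref{stein}, we only have to prove that (1) implies (2), and we may work with Weinstein structures.

Call a Weinstein structure on a $4$-dimensional domain \emph{regular} if its critical points are nondegenerate and no Liouville trajectory runs from a point of index $2$ to another critical point. We can then rearrange the critical values, keeping the Liouville field, so that a level $Y$ separates the points of index at most $1$ from those of index $2$. This level bounds a connected Weinstein $1$-handlebody, so it is a tight $\#_k\,S^1\times S^2$. The stable disks of the points of index $2$ meet it in a Legendrian link $\Lambda$. The flow identifies any two choices of $(Y,\Lambda)$, so $\Phi(Y,\Lambda)$ is an invariant of the regular structure. For $|P|$ it equals $[P]$, by Proposition~\ref{inverse}. It remains to show that it does not change in a Weinstein homotopy.

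We use the Cerf theory of Weinstein structures \cite[Chapters 9 and 12]{ce}. The holonomy between nearby regular levels can be altered by any small contact isotopy \cite[Lemma 12.5]{ce}, so stable and unstable manifolds can be put in general position. In a $3$-dimensional level, a point of index $2$ has circles as its stable and unstable sets, and a point of index $1$ has a finite stable set. A birth point has a point or an arc as its stable set, and for indices $1,2$ its unstable set is a disk.

Counting dimensions, we may assume that the structure is regular except at finitely many times, at each of which exactly one of the three cases below occurs. At these times no trajectory runs from a point of index $2$ to a critical point, except for the one in Case 2. Nor does any run from a birth point of indices $1,2$ to a point of index at most $1$. Between these times $(Y,\Lambda)$ is constant up to contactomorphism, by Gray stability and isotopy extension. In each case we choose levels at the exceptional time; they stay transverse to the Liouville field at nearby times.

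\smallskip
\emph{Case 1: a birth or death of indices $0,1$.} Choose $Y$ above the birth point. Then $(Y,\Lambda)$ varies continuously, and $\Phi$ does not change.

\smallskip
\emph{Case 2: one trajectory between two points of index $2$.} Make the point where it starts the lowest one of index $2$, and let $Y$ and $Y_+$ be levels just below and above it. The stable disks of the other points of index $2$ meet $Y_+$ in a link $L$, which moves by a Legendrian isotopy. Just before and after the exceptional time $\Lambda=K\cup L^\downarrow$, so Lemma~\ref{slide} applies.

\smallskip
\emph{Case 3: a birth or death of indices $1,2$.} Put the birth point above all points of index at most $1$ and below all points of index $2$. Let $Y_+$ be a level just above it, and $L\subset Y_+$ the attaching link of the points of index $2$. Before the birth the invariant is $\Phi(Y_+,L)$. After it, let $Y$ be a level between the two new critical points. The new attaching circle $K$ meets the new belt sphere transversally in one point, and the invariant is $\Phi(Y,K\cup L^\downarrow)$. The two agree by Lemma~\ref{cancel}.
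\end{proof}

\begin{Rem}\label{marked}
Giroux and Pardon ask, more precisely, whether each individual deformation equivalence is induced by a sequence of their moves. Theorem~\ref{main} produces a sequence of moves whenever a deformation equivalence exists. We do not prove that the sequence can be chosen to induce a prescribed equivalence, and we make no claim in higher dimensions.
\end{Rem}

\section{Examples}

\subsection{Example 1}

The trivial fibrations whose fibers are a one-holed torus and a pair of pants both have total space $\natural_2\,S^1\times D^3$. A common stabilization is $(F;c)$, where $F$ is a two-holed torus and $c$ is nonseparating. Indeed, cut $F$ along an arc crossing $c$ once. We get the first fiber if the arc joins the two boundary components, and the second if both of its ends lie on one of them.

\subsection{Example 2}

Every Stein filling of $S^3$ or of $\#_k\,S^1\times S^2$ is deformation equivalent to the standard one \cite[Chapter 16]{ce}. So by Theorem~\ref{main} any two PALF's on $\natural_k\,S^1\times D^3$ have a common positive stabilization. In particular every PALF on $D^4$, after positive stabilizations, is equivalent to an iterated stabilization of the projection $D^2\times D^2\to D^2$.

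\subsection{Example 3}

Deformation equivalence cannot be weakened to diffeomorphism in Theorem~\ref{main}. Attach a Stein handle to $D^4$ along a Legendrian unknot with $tb=-3$ and rotation number $0$ or $2$. Both results are diffeomorphic to the disk bundle over $S^2$ with Euler number $-4$, but only the first has $c_1=0$. Hence their PALF's have no common positive stabilization.

\end{document}
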